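\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[2][]{\lVert #2\rVert_{#1}}

\begin{document}
\title{Explicit tree codes for analog signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An online code for an analog signal emits a constant number of reals for each
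real sample that it reads. It is linear, causal, and adds no energy. Schulman
and Srivastava proved that a random code of this kind suppresses adversarial
$\ell_1$ noise, at every time $t$, to within a factor $t^\delta$ of the best
block code, and they asked for an explicit construction. We give one. Our code
loses only a power of $\log t$, and some such power is necessary. It also
keeps this guarantee when the adversary erases up to a $1-\eps$ fraction of
every suffix of the transmission. It is thus a tree code over the reals with
constant rate, distance close to one, and polylogarithmic condition number.
Rounding its output gives asymptotically good discrete tree codes, whose
explicit construction was achieved only recently. The main tool is a sparse
matrix with heavy-tailed entries, many of whose rows are dominated by a single
term. For channels without erasures we also obtain any rate below one, with
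polylogarithmic encoding and decoding work per sample.

\textsc{Keywords:} \emph{Online coding, Tree codes, Analog signals, Euclidean
sections, Explicit constructions.}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem}
A source produces real numbers $x_1,x_2,\dots$, one per time step. On reading
$x_i$ the sender transmits a vector $(\C x)_i\in\R^k$ that depends linearly on
$x_1,\dots,x_i$. The number $k$ is a constant, and the sender may not amplify:
\begin{equation}\label{eq:energy}
  \norm[2]{(\C x)_{[t]}}\le\norm[2]{x_{[t]}}\quad\text{for all }t. \tag{$*$}
\end{equation}
Here the subscript $[t]$ selects the first $t$ steps. An adversary who knows
$x$ adds noise $y$. At each time $t$ the receiver must produce an estimate
$\hat x$ of $x_{[t]}$.

A sender who saw all $t$ samples in advance could use a Euclidean section of
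$\ell_1$ \cite{FLM77,Kas77} and achieve
$\norm[2]{\hat x-x}=O(t^{-1/2})\norm[1]{y}$. A causal sender cannot protect
the latest samples so well. Schulman and Srivastava \cite{SS19} formulated
what should be asked instead. Call $t-i+1$ the \emph{age} of step $i$, fix
$\mu\in(0,1]$, and put
\begin{equation}\label{eq:norms}
 \norm[\star]{x}=\Big(\sum_{i\le t}(t-i+1)^{\mu}\norm[2]{x_i}^2\Big)^{1/2},
 \qquad
 \norm[\dagger]{y}=\sum_{i\le t}(t-i+1)^{-(1-\mu)/2}\norm[1]{y_i}.
\end{equation}
The requirement is
\begin{equation}\label{eq:loss}
  \norm[\star]{\hat x-x}\le L(t)\,\norm[\dagger]{y}\quad\text{for all }t.
  \tag{$**$}
\end{equation}
We call $L(t)$ the \emph{loss}. For $\mu=1$, for example, the first half of
the signal is recovered with error $O(L(t)\,t^{-1/2})\norm[1]{y}$, which is
$L(t)$ times the block coding bound.

It is shown in \cite{SS19} that for each $\delta>0$ a suitable Gaussian matrix
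has loss $O(t^\delta)$, with $k$ depending on $\delta$, and that every code
has $\max_{t\le T}L(t)=\Omega(\sqrt{\log T})$. That paper names an explicit
construction as its most fundamental open question. It also asks for a smaller
loss, a better rate, and a decoder that does not solve a linear program afresh
at each step.

There is a further gap between \eqref{eq:loss} and the discrete tree codes
\cite{Sch96} on which it is modeled. A tree code tolerates the complete
destruction of a constant fraction of its symbols. The bound \eqref{eq:loss}
says nothing about a link that drops packets, and one large outlier makes it
useless. Our aim is an explicit code with both kinds of protection.

\subsection{An easier problem: channels without erasures}
We first treat the model of \cite{SS19} as it stands.

\begin{theorem}[\textbf{Informal, see Theorem~\ref{thm:pre}}]\label{thm:inf1}
At every rate below one there is an explicit code satisfying
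\eqref{eq:energy} and \eqref{eq:loss}, for all $\mu$ at once, with loss
$(\log t)^{O(1)}$. The encoder and the decoder perform $(\log t)^{O(1)}$
arithmetic operations at step $t$.
\end{theorem}

This code sends the signal together with a short sketch of every dyadic
interval. About $\log t$ interval lengths share the channel, so most lengths
get a vanishing part of it. For this reason the code cannot repair a burst of
erasures that covers a constant fraction of the transmission.

\subsection{The erasure requirement and our main result}
Let $F\subseteq[t]$ be the set of steps that reach the receiver. Only the last
$d$ steps carry information about the last $d$ samples. So, for every $d$, at
least $d/k$ of the last $d$ steps must survive if $x_{[t]}$ is to be
determined at all. We call $F$ \emph{$\eps$-dense} (at time $t$) if
\[
  |F\cap(t-d,t]|\ge\eps d\quad\text{for all }1\le d\le t .
\]
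Our main result is that this necessary condition is sufficient, up to the
value of the constant, even in the presence of noise.

\begin{theorem}[\textbf{Informal, see Theorem~\ref{thm:main}}]\label{thm:inf2}
For all $\mu,\eps\in(0,1]$ there is an explicit code of constant rate that
satisfies \eqref{eq:energy}, and that satisfies \eqref{eq:loss} with loss
$(\log t)^{O(1)}$ whenever the receiver sees an $\eps$-dense set of steps.
The decoder solves a linear program.
\end{theorem}

The adversary chooses the erasures as well as the noise, and the sender learns
neither. The code does not depend on the length of the transmission. It also
tolerates errors of arbitrary size, at unknown positions, in up to a
$(1-\eps)/2$ fraction of every suffix, although our decoder for that case is
not efficient.

\subsection{Analog codes and discrete tree codes}
If the input is restricted to small integers and the output is rounded, the
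code of Theorem~\ref{thm:inf2} becomes a tree code with constant rate and
distance $1-\eps$ over alphabets of polynomial size
(Section~\ref{sec:discrete}). Any proof of Theorem~\ref{thm:inf2} must
therefore construct asymptotically good tree codes explicitly. That problem
was open from \cite{Sch96} until the recent independent work of Dittmer and
Ostrovsky \cite{DO26} and Wang \cite{Wan26}.

Those two constructions add up Cauchy matrices, one for each dyadic scale, and
keep the scales apart by shifting the digits of a large symbol. Over the reals
a shift is a multiplication by a small number. Even a constant factor at each
of $\log t$ scales costs a power of $t$, and the factor would also have to
overcome the condition numbers of the Cauchy blocks. We give all scales the
same weight. The terms within a row are kept apart by pseudorandom
coefficients whose whole range is polylogarithmic.

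\subsection{Related work}
Real-time coding for control goes back to Sahai and Mitter \cite{SM06}. On the
discrete side, the explicit tree codes preceding \cite{DO26,Wan26} lose
$\log\log$ factors in rate or in distance; see \cite{CHS18,BCY22}, and
\cite{CSS26} for an explanation. Shifted sums were also used by Yankovitz
\cite{Yan25}. We take two devices from this literature: overlapping windows to
protect the newest symbols \cite{CHS18}, and the schedule of \cite{BCY22}, in
the form given in \cite{Wan26}, to remove the time horizon.

On the analog side, Guruswami, Lee and Razborov \cite{GLR10} constructed
explicit sections of $\ell_1^n$ of proportional dimension with distortion
$(\log n)^{O(\log\log\log n)}$. Our block sketch follows the plan of Indyk
\cite{Ind07} and of \cite{GLR10}, which is to hash the coordinates into cells
and apply an incoherent matrix to each cell. For the hashing we use
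dispersers, as was done for selectors in \cite{Ind02}. For blocks of
polylogarithmic size we use the tensor product argument of Indyk and Szarek
\cite{IS10}. Block codes that remain well conditioned after erasures are
studied in \cite{FM12}.

Random weights that single out one term are familiar from the isolation lemma
\cite{MVV87}, and inverse powers of uniform variables are used in precision
sampling \cite{AKO11}. There the input is fixed before the weights are drawn.
Here the weights are fixed and the adversary chooses the input, and
Lemma~\ref{lem:dominant} is the step that deals with this. The combination of
an inner code with a sampling graph is in the spirit of distance amplification
for block codes \cite{ABNNR92,AEL95}.

\subsection{Discussion}
Three questions remain. The exponent of $\log t$ in our loss is a large
constant, while the lower bound has exponent $1/2$. The rate in
Theorem~\ref{thm:inf2} is a small constant, and we do not know the best
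tradeoff between rate and erasure fraction at polylogarithmic loss. Finally,
we do not know how to correct a constant fraction of outliers at unknown
positions in polynomial time, as \cite{Wan26} does for discrete alphabets.

\section{Online codes and robustly invertible matrices}

\subsection{Notation}
Logarithms are to base $2$ unless written $\ln$. A \emph{causal matrix} with
$k$ outputs per step and horizon $T\le\infty$ is a linear map $\C$ for which
$(\C x)_i\in\R^k$ depends only on $x_1,\dots,x_i$, for each $i\le T$. Its
first $t$ steps form a $kt\times t$ matrix $\C_t$. We call $\C$
\emph{explicit} if $\C_t$ is rational and can be computed deterministically in
time polynomial in $t$. We write $\norm{\C}$ for the Euclidean operator norm.
By causality, $\norm{\C}\le1$ is equivalent to \eqref{eq:energy}.

The norms \eqref{eq:norms} always refer to the current time $t$. We write
$\norm[\dagger,F]{y}$ for the second sum restricted to $i\in F$. The norms
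used in \cite{SS19} are $t^{-\mu/2}\norm[\star]{x}$ and, within a factor
$\sqrt k$, $t^{(1-\mu)/2}\norm[\dagger]{y}$. This accounts for the factor
$t^{1/2}$ in the statements there.

The quantity $\norm[\star]{x}^2$ is a nonnegative combination of the prefix
energies $\norm[2]{x_{[j]}}^2$, with coefficients $(t-j+1)^\mu-(t-j)^\mu$.
Hence every causal matrix with $\norm{\C}\le1$ satisfies
\begin{equation}\label{eq:contract}
 \norm[\star]{\C x}\le\norm[\star]{x},\qquad
 \norm[\dagger]{\C x}\le\sqrt{k(1+\ln t)}\,\norm[\star]{x}.
\end{equation}
The second inequality follows from the first by Cauchy--Schwarz.

\subsection{The main theorem and the code}

\begin{theorem}[\textbf{The encoding matrix}]\label{thm:main}
For all $\mu,\eps\in(0,1]$ there are constants $k,C$ and an explicit causal
matrix $\C$, with $k$ outputs per step and infinite horizon, that has the
following properties.
\begin{enumerate}
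\item $\norm{\C}\le1$.
\item For every $t$, every $\eps$-dense $F\subseteq[t]$ and every $x\in\R^t$,
\[
  \norm[\star]{x}\le C(\log 2t)^C\,\norm[\dagger,F]{\C x}.
\]
\item After preprocessing, $\C_t$ and its transpose can be applied to a vector
with $Ct(\log2t)^C$ arithmetic operations.
\end{enumerate}
\end{theorem}

Together with \eqref{eq:contract}, item (2) says that the surviving rows form
an embedding of weighted $\ell_2$ into weighted $\ell_1$ with polylogarithmic
distortion. The decoding guarantees follow at once.

\begin{corollary}[\textbf{Decoding}]\label{cor:dec}
Let $z=\C x+y$ and $L=C(\log2t)^C$.
\begin{enumerate}
\item Let $F$ be $\eps$-dense. Any minimizer $\hat x$ of
$\norm[\dagger,F]{z-\C\hat x}$ satisfies
$\norm[\star]{\hat x-x}\le2L\norm[\dagger,F]{y}$. For $0<\zeta\le1$, an
estimate with error at most $3L\norm[\dagger,F]{y}+\zeta\norm[\star]{x}$ can be
found with $O(t(\log2t)^{O(1)}\log(2/\zeta))$ arithmetic operations.
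\item Call $E\subseteq[t]$ admissible if $|E\cap(t-d,t]|\le(1-\eps)d/2$ for
all $d\le t$. There is a decoder, which sees only $z$, such that
$\norm[\star]{\hat x-x}\le2L\norm[\dagger,{[t]\setminus E}]{y}$ for every
admissible $E$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Minimality gives $\norm[\dagger,F]{\C(\hat x-x)}\le2\norm[\dagger,F]{y}$,
and Theorem~\ref{thm:main} applies. For the fast version, absorb the weights
into the surviving rows and the columns of $\C_t$, and divide by
$\sqrt{k(1+\ln t)}$. By \eqref{eq:contract} the resulting matrix satisfies the
hypothesis of Lemma~\ref{lem:polyak} with parameter $L\sqrt{k(1+\ln t)}$.
Apply that lemma with starting point $0$.

(2) Minimize $\norm[\dagger,{[t]\setminus\hat E}]{z-\C\hat x}$ over all
$\hat x$ and all admissible $\hat E$. The set $F=[t]\setminus(E\cup\hat E)$ is
$\eps$-dense, and
$\norm[\dagger,F]{\C(\hat x-x)}\le2\norm[\dagger,{[t]\setminus E}]{y}$.
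\end{proof}

\section{Overview}

The code has two stages. The first is the code $\cP$ of
Theorem~\ref{thm:inf1}, built in Section~\ref{sec:pre}. For every $x$ there is
an age $d$ around which $u=\cP x$ has substantial entries at a
$1/\mathrm{polylog}$ fraction of the steps. The second stage has to turn this
into a $1-\eps$ fraction of the later steps.

Each output of the second stage is a combination of polylogarithmically many
earlier entries of $u$, at lags that imitate the harmonic distribution. Such a
combination looks at every time scale, so most outputs include a substantial
term. The danger is cancellation. To control it we give the terms coefficients
proportional to $U^{-2}$, with $U$ uniform on $(0,1]$. If $u$ were fixed and
the coefficients random, then with constant probability a single term would
outweigh all the others together, whatever their sizes and signs. Pairwise
independence is enough for this, so polylogarithmically many seeds would do.

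To remove the randomness we cut time into \emph{frames} of polylogarithmic
length and transmit the outputs for all seeds. Each frame is encoded by a
short Euclidean section, and seed $s$ uses coordinate $s$ of every encoded
frame. This keeps the rate constant. The norms of the frames do not depend on
$s$, so the terms that ought to dominate can be identified from these norms
alone. The adversary can still make a frame unusually small or large at some
seeds. Lemma~\ref{lem:dominant} shows that the cost of this is a constant
factor, plus a constant number of outputs per seed for each frame involved.
The second cost is paid once per frame, although the frame takes part at
$\log t$ scales. A constant redundancy therefore covers it.

The frames of the distant past are far more numerous than the outputs in the
suffix under study, so they cannot be charged a constant each.
Lemma~\ref{lem:old} chooses the suffix by a maximum principle and shows that
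their total charge is small. Section~\ref{sec:matrix} protects the last few
frames by recursion and removes the time horizon.

\section{Dyadic sketches}\label{sec:pre}

\subsection{Technical preliminaries}
We use the dispersers of Ta-Shma, Umans and Zuckerman with error $1/2$. Their
construction has degree $D=(\log n)^{O(1)}$ and $W=\Omega(sD/\log^3n)$
outputs. We need only the following consequence.

\begin{fact}[\cite{TUZ07}]\label{fct:disp}
There is an absolute constant $c$ such that the following holds. Let $n\ge2$
and $s\le n$ be powers of two, and let $\Delta=(\log2n)^c$. There are integers
$D\le\Delta$ and $W\ge s/\Delta$, and maps $h_1,\dots,h_D:[n]\to[W]$
computable in time polynomial in $\log n$, such that
$|\bigcup_jh_j(S)|\ge W/2$ whenever $|S|\ge s$. In particular $W\le2sD$.
\end{fact}

\begin{fact}\label{fct:gold}
Let $m$ be a power of $4$ and let $\kappa\le m$. There is an
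$m\times\kappa m$ matrix $\Phi$ with entries $\pm m^{-1/2}$ and
$\norm{\Phi}=\sqrt\kappa$, in which distinct columns have inner product at
most $2m^{-1/2}$ in absolute value. Both $\Phi$ and its transpose can be
applied with $O(\kappa m\log 2m)$ operations.
\end{fact}

\begin{proof}
Take the columns $m^{-1/2}\big((-1)^{\mathrm{Tr}(bw^3+b'w)}\big)_{w\in\F_m}$,
for $\kappa$ values of $b\in\F_m$ and all $b'\in\F_m$. Each $b$ gives a
Walsh--Hadamard basis with some rows negated. For different values of $b$ the
bound is Weil's \cite[Theorem 5.38]{LN97}.
\end{proof}

\subsection{Sketching one block}

\begin{lemma}\label{lem:sketch}
Let $n\ge2$ be a power of two and $g$ a positive integer. There is a rational
matrix $A$ with $n$ columns and at most $n/g$ rows such that $\norm{A}\le1$
and
\[
 \sqrt n\,\norm[2]{x}\le(g\log2n)^{O(1)}\big(\norm[1]{x}+\norm[1]{Ax}\big)
 \quad\text{for all }x\in\R^n .
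\]
Both $A$ and its transpose can be applied with $n(g\log2n)^{O(1)}$ operations,
including the cost of the construction.
\end{lemma}

\begin{proof}
Let $x_s^*$ be the $s$-th largest of the $|x_a|$. Then
$\norm[2]{x}^2\le\sum_s s(x_s^*)^2$, where $s$ runs over the $\log2n$ powers
of two up to $n$. For each such $s$ we construct a matrix $A^{(s)}$ with at
most $n/(g\log2n)$ rows and norm $(g\log2n)^{O(1)}$, such that
\begin{equation}\label{eq:level}
 \sqrt{ns}\,x_s^*\le(g\log2n)^{O(1)}\big(\norm[1]{x}+\norm[1]{A^{(s)}x}\big).
\end{equation}
The lemma follows on stacking these matrices and dividing by an integer bound
on the norm.

Take $D$, $W$ and $h_j$ from Fact~\ref{fct:disp}, and put
$\kappa=16Dg\log2n$. If $n/W\le\kappa^2$, then $n/s\le2D\kappa^2$. In this
case \eqref{eq:level} follows from $sx_s^*\le\norm[1]{x}$, and no rows are
needed.

Otherwise let $m$ be the power of $4$ with
$2n/(W\kappa)<m\le8n/(W\kappa)$. Then $\kappa\le m$ and
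$\lceil n/W\rceil\le\kappa m$. For each $j\le D$, cut the fibers of $h_j$ into
\emph{cells} of size at most $\lceil n/W\rceil$. This can be done with at most
$2W$ cells for each $j$. Let $A^{(s)}x$ list the vectors $\Phi x_V$ for all
these cells $V$, where $\Phi$ is from Fact~\ref{fct:gold} and $x_V$ is padded
with zeros. There are at most $2DWm\le n/(g\log2n)$ rows, and the norm is at
most $\sqrt{D\kappa}$.

For $a\in V$, take the inner product of $\Phi x_V$ with the column assigned to
$a$. This gives
\[
  |x_a|\le2m^{-1/2}\big(\norm[1]{x_V}+\norm[1]{\Phi x_V}\big).
\]
Let $S$ index the $s$ largest entries of $x$. Some $h_j$ takes at least
$W/(2D)$ values on $S$, so $S$ meets at least that many of the cells of $h_j$.
Choose one $a\in S$ in each of them and sum:
\[
  \frac{W\sqrt m}{4D}\,x_s^*\le\norm[1]{x}+\norm[1]{A^{(s)}x}.
\]
Since $W\sqrt m\ge\sqrt{nW/\kappa}\ge\sqrt{ns/(\Delta\kappa)}$, this proves
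\eqref{eq:level}.
\end{proof}

\subsection{The matrix $\cP$ and its real-time decoder}

\begin{theorem}\label{thm:pre}
There is an absolute constant $C_0$ such that for every power of two $g$ there
is an explicit causal matrix $\cP$ with the following properties. It has
infinite horizon, two outputs per step, and $\norm{\cP}\le1$. Its second
output is zero except at steps divisible by $g$. Put
$L_0(t)=(2g\log2t)^{C_0}$. For all $t$, all $\mu\in(0,1]$ and all $x$,
\begin{equation}\label{eq:pre}
  \norm[\star]{x}\le L_0(t)\,\norm[\dagger]{\cP x}.
\end{equation}
Moreover, a decoder that does not depend on $\mu$ reads $\cP x+y$ and holds at
each time $t$ an estimate with
$\norm[\star]{\hat x-x}\le L_0(t)\norm[\dagger]{y}$. The encoder and the
decoder perform at most $L_0(t)$ arithmetic operations at step $t$.
\end{theorem}

The outputs that are always zero need not be sent, so the rate is at least
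$g/(g+1)$.

\begin{proof}
For $j\ge1$ let $g_j$ be the least power of two with $g_j\ge2gj^2$. Since
$\sum_j1/g_j<1/g$ and $g_j$ divides $g_{j+1}$, we can greedily choose pairwise
disjoint residue classes $P_j$ modulo $g_j$ that consist of multiples of $g$.
Let $A_j$ be the matrix of Lemma~\ref{lem:sketch} with parameters $2^j$ and
$g_j$.

For a dyadic interval $I=(b2^j,(b+1)2^j]$ with $j\ge1$, let $I'=I+2|I|$.
Define $(\cP x)_i=\frac12(x_i,p_i)$, where the entries of $A_jx_I/j$ are
placed in $p$ at the steps of $I'\cap P_j$, and all other $p_i$ are zero. This
map is causal, and $\norm{\cP}^2\le\frac14(1+\sum_jj^{-2})\le1$. The encoder
spreads the computation of $A_jx_I$ over the steps of $I+|I|$.

The map $J_jv=\frac12(v,A_jv/j)$ satisfies
\[
  L_j^{-1}\norm[2]{v}\le2^{-j/2}\norm[1]{J_jv}\le\norm[2]{v},
  \qquad L_j=(2gj)^{O(1)} .
\]
At the end of $I'$ the receiver has a noisy copy of $J_jx_I$. Twice the
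received first coordinates give an estimate of $x_I$ with error at most
$2\norm[1]{y_I}$. Starting from it, the receiver runs $O(jL_j^2)$ iterations
of Lemma~\ref{lem:polyak} for the matrix $2^{-j/2}J_j$, spread over the steps
of $I+3|I|$. The result $\hat x_I$ satisfies
\begin{equation}\label{eq:local}
 \norm[2]{\hat x_I-x_I}\le5L_j|I|^{-1/2}\norm[1]{y_{I\cup I'}} .
\end{equation}
For a singleton $I$ we put $I'=\emptyset$ and keep the initial estimate, which
obeys a bound of the same form. At step $t$ only the lengths $2^j\le t$ are
active, and each takes $(2gj)^{O(1)}$ operations.

Call a dyadic interval $I\subseteq[t]$ \emph{finished} if it is a singleton or
if $\max I+3|I|\le t$. The maximal finished intervals partition $[t]$, and
$\hat x$ is the concatenation of their estimates. Let $I$ be one of them.
Since $I$ is finished and its parent is not, all ages in $I\cup I'$ lie
between $|I|$ and $8|I|$. In particular each step lies in at most $8$ of the
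sets $I\cup I'$. By \eqref{eq:local},
\[
 \norm[\star]{\hat x-x}
 \le\sum_I(8|I|)^{\mu/2}\norm[2]{\hat x_I-x_I}
 \le(2g\log2t)^{O(1)}\sum_I|I|^{-(1-\mu)/2}\norm[1]{y_{I\cup I'}}
 \le L_0(t)\norm[\dagger]{y}.
\]
The decoder returns $0$ on input $0$. Taking $y=-\cP x$ gives \eqref{eq:pre}.
\end{proof}

\section{Sparse matrices with heavy-tailed entries}\label{sec:heavy}

From now on $\mu$ and $\eps$ are fixed, and constants may depend on them. In
this section the horizon $T$ is finite and larger than a suitable constant,
and $\ell=\lceil\log T\rceil$. We use $\cP$ with $g=1$.

\subsection{Technical preliminaries}
Let $\beta_0(h)=1/h$ for $1\le h\le T$ and $\beta_0(h)=0$ otherwise. Put
$Z=\sum_h\beta_0(h)$.

\begin{lemma}[\textbf{Sparse harmonic lags}]\label{lem:lags}
For $0<\lambda\le1$ there is an integer $r=\Theta(Z^2\ell/\lambda^2)$, with
$r\ge\ell$, for which the following can be computed in time polynomial in $T$
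and $r$: a rational function $\beta\ge0$ on the integers, supported on at most
$r$ points of $[T]$, with $\sum_h\beta(h)=Z$, such that
\begin{equation}\label{eq:spec}
 \norm[2]{(\beta-\beta_0)*\theta}\le\lambda\norm[2]{\theta}
 \quad\text{for all $\theta$ supported on }[T].
\end{equation}
\end{lemma}

\begin{proof}
Draw $r$ independent lags with distribution $\beta_0/Z$, and give each the
mass $Z/r$. The convolution in \eqref{eq:spec} may be computed in
$\mathbb Z/2T\mathbb Z$. So it suffices that the real and imaginary parts of
the $2T$ Fourier coefficients of $\beta-\beta_0$ are at most $\lambda/2$ in
absolute value. By Hoeffding's inequality, each of these conditions fails with
probability at most $2\exp(-r\lambda^2/(8Z^2))$. For suitable $r$ these bounds
sum to less than $1/2$. The method of pessimistic estimators \cite{Rag88} then
finds the lags one at a time.
\end{proof}

In the next lemma, and below, $\E_s$ and $\Prob_s$ refer to a uniformly chosen
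row index $s$.

\begin{lemma}[\textbf{Short sections}, after \cite{IS10}]\label{lem:inner}
For every $c$ there are constants $k_1\in\mathbb N$ and $c_0\in(0,1)$ such
that for each $N\le\ell^c$ one can compute, in time polynomial in $T$, a
rational $k_1N\times N$ matrix $G$ with entries in $[-1,1]$ and
\[
 \E_s(Gw)_s^2\le\norm[2]{w}^2,\qquad
 \Prob_s\big[|(Gw)_s|\ge c_0\norm[2]{w}\big]\ge c_0
 \qquad\text{for all }w\in\R^N .
\]
\end{lemma}

\begin{proof}
Let $p=\lceil3c\rceil$ and $N_0=\lceil N^{1/p}\rceil$. For an absolute
constant $k_0$ there is a $k_0N_0\times N_0$ matrix $G_0$ with entries
$\pm\frac12$ such that $\E_s(G_0w)_s^2\le\norm[2]{w}^2$ and
$\E_s|(G_0w)_s|\ge\norm[2]{w}/8$ for all $w$. Indeed, random signs work, by
Khintchine's inequality, concentration and a net argument; see \cite{Sch81}.
There are $2^{O(N_0^2)}=T^{o(1)}$ candidates. Each can be tested in time
$2^{O(N_0^2)}$, the second property by listing the vertices of the polytope
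$\{w:\norm[1]{G_0w}\le1\}$.

Upper $\ell_2$ bounds multiply under tensor products. So do lower $\ell_1$
bounds. If $G'$ and $G''$ have lower constants $c'$ and $c''$, and $V$ is a
matrix with columns $V_j$, then
\[
 \E_{s'}\E_{s''}|(G'VG''^{\mathsf T})_{s's''}|
 \ge c''\,\E_{s'}\Big(\sum_j(G'V_j)_{s'}^2\Big)^{1/2}
 \ge c''\Big(\sum_j\big(\E_{s'}|(G'V_j)_{s'}|\big)^2\Big)^{1/2}
 \ge c'c''\Big(\sum_j\norm[2]{V_j}^2\Big)^{1/2}.
\]
Thus $G_0^{\otimes p}$ has constants $1$ and $8^{-p}$. By the Paley--Zygmund
inequality, at least a $64^{-p}/4$ fraction of the entries of
$G_0^{\otimes p}w$ have size at least $8^{-p}\norm[2]{w}/2$. This matrix has
between $N$ and $k_1N$ rows, where $k_1=(2k_0)^p$. Keep $N$ columns, pad with
zero rows, and take $c_0=64^{-p}/(4k_1)$.
\end{proof}

\subsection{The matrix $\cH$}\label{sec:H}
We choose the parameters in the following order. Put
\[
 M=4\ell L_0(T),\qquad\Gamma=\lceil ZM^{3/2}\rceil,\qquad
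 \lambda=\Gamma^{-\lceil6/\mu\rceil},
\]
and take $r$ and $\beta$ from Lemma~\ref{lem:lags}. Let $Q$ be a prime in
$[r^3,2r^3]$, and let $R=Q^4$. Then $R=\ell^{O(1)}$. Take $G$, $k_1$ and $c_0$
from Lemma~\ref{lem:inner} with $N=2R$. Finally define the constants
\[
 K_1=\frac{90}{\mu},\qquad K=\frac{65K_1}{\eps},\qquad
 \sigma=\frac{c_0^{3/2}}{72},\qquad
 q=\Big\lceil\frac{24K^2}{c_0^2\sigma}\Big\rceil .
\]
Since $T$ is large, we have $Q\ge qr^2$, $r/Q\le\sigma/(2K)$ and
$16\lambda^2\Gamma^2\le\eps/16$.

\emph{Frames.} The input of $\cH$ is a sequence $u$ with two entries per step.
Frame $a$ consists of the steps $((a-1)R,aR]$. Let $u^{(a)}\in\R^{2R}$ be the
part of $u$ in frame $a$, and put $z_a=Gu^{(a)}$. We index the rows of $G$ by
\emph{seeds} $s=(s_0,s_1,s_2,s_3,s_4)\in\F_Q^4\times[2k_1]$.

\emph{Checks.} A \emph{check} is a pair $(i,j)$, where $i$ is a frame and
$j\in[q]$. It \emph{reads} the frames $a\ge1$ with $\beta(i-a)>0$. All of
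these precede $i$. A check shares a frame with fewer than $qr^2$ other checks.
So we can greedily choose colors $\chi(i,j)\in\F_Q$ such that distinct checks
that read a common frame have distinct colors. Fix an injection $\iota$ from
the support of $\beta$ into $\F_Q$. If $(i,j)$ reads $a$, define
$U_{ija}(s)\in\{1/Q,2/Q,\dots,1\}$ by
\[
 Q\,U_{ija}(s)\equiv\big(s_0+s_1\chi(i,j)\big)
   +\big(s_2+s_3\chi(i,j)\big)\,\iota(i-a)\pmod Q .
\]
For a uniform seed these variables have two properties.
\begin{itemize}
\item[(I1)] Within one check, the $U_{ija}$ are uniform and pairwise
independent.
\item[(I2)] If two distinct checks read a common frame, their families
$(U_{ija})_a$ are independent of each other.
\end{itemize}
The value of the check $(i,j)$ at the seed $s$ is
\begin{equation}\label{eq:check}
 v_{ij}(s)=\sum_{a}\Big(\frac{\beta(i-a)}{U_{ija}(s)}\Big)^2z_a(s),
\end{equation}
summed over the frames that it reads. Let $v_i\in\R^{2qk_1R}$ list these
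values for all $j$ and all $s$.

\emph{Transmission.} The vector $v_i$ is sent during frame $i$. Apply to it a
second matrix $G'$ from Lemma~\ref{lem:inner}, with constants $k_1'$ and
$c_0'$. Split the entries of $G'v_i$ into $R$ groups of equal, constant size.
Take a regular graph of constant degree on $R$ vertices in which any two sets
of densities at least $\eps/2$ and $c_0'$ are joined by an edge. Since $R$ is
a square, a constant power of the Gabber--Galil expander \cite{GG81} will do.
Identify both the steps of the frame and the groups with the vertices, and let
each step carry the groups of its neighbors. This defines $\cH u$.

At least a $c_0'$ fraction of the groups contain an entry of size at least
$c_0'\norm[2]{v_i}$. Therefore
\begin{equation}\label{eq:out}
 \text{any $\eps R/2$ steps of frame $i$ carry an entry of size at least }
 c_0'\norm[\infty]{v_i}.
\end{equation}
The matrix $\cH$ is causal and has a constant number of outputs per step. Each
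row and each column has $\ell^{O(1)}$ nonzero entries, each of size
$\ell^{O(1)}$. Hence $\norm{\cH}=\ell^{O(1)}$.

\subsection{Checks with a dominant term}
Fix an input $u$, and write
\[
  m_a=\norm[2]{u^{(a)}},\qquad\theta_a=\sqrt{m_a}.
\]
In the next lemma $\cF$ is a set of frames whose checks we examine, and $\cA$
is the set of frames from which a dominant term may come. The number $B_a$ is
the factor by which we allow $|z_a(s)|$ to exceed $m_a$. All sums over $a$ run
over the frames that have $m_a>0$ and are read by a check of some $i\in\cF$.

\begin{lemma}\label{lem:dominant}
Let $\cF$ and $\cA$ be sets of frames, and let $B_a\ge1$ be numbers with
$B_a=1$ for $a\in\cA$. Put $\nu_i=\sum_a\beta(i-a)\theta_a\sqrt{B_a}$. Suppose
that
\begin{equation}\label{eq:hyp}
 \sum_aB_a^{-2}\le K|\cF|,\qquad\text{and}\qquad
 \sum_{a\in\cA}\beta(i-a)\theta_a\ge\frac{\nu_i}{K}>0
 \quad\text{for all }i\in\cF .
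\end{equation}
Then $\norm[\infty]{v_i}\ge\nu_i^2$ for at least $|\cF|/q$ of the frames
$i\in\cF$.
\end{lemma}

\begin{proof}
Let $b_a(s)=|z_a(s)|/m_a$. The function $b_a$ may be correlated with the
variables $U_{ija}$ in any way. We use only that $\E_sb_a^2\le1$ and
$\Prob_s[b_a\ge c_0]\ge c_0$. For $i\in\cF$ put
\[
 p_{ia}=\frac{\sigma\beta(i-a)\theta_a}{\nu_i},\qquad
 p_i=\sum_{a\in\cA}p_{ia},\qquad
 \Lambda_i=\frac{c_0\nu_i^2}{\sigma^2}.
\]
These numbers do not depend on the seed. They satisfy
\begin{equation}\label{eq:p}
 \sum_ap_{ia}\sqrt{B_a}=\sigma,\qquad p_i\ge\sigma/K,\qquad
 \Lambda_i/2\ge\nu_i^2 .
\end{equation}
The term of frame $a$ in \eqref{eq:check} has absolute value
$\Lambda_i(b_a/c_0)(p_{ia}/U_{ija})^2$.

\emph{A pointwise inequality.} Fix a check $(i,j)$. For each frame $a$ that it
reads, let $E_{ija}$ be the event that $a\in\cA$ and $U_{ija}\le p_{ia}$. Let
$E'_{ija}$ be the union of the events $E_{ija'}$ over $a'\ne a$. For $b\ge0$
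put
\[
 \phi_{ija}(b)=\min\Big\{1,\frac{2b}{c_0}
   \Big(\frac{p_{ia}}{U_{ija}}\Big)^2\Big\}.
\]
We claim that, at every seed,
\begin{equation}\label{eq:point}
 \one\big[|v_{ij}|\ge\Lambda_i/2\big]\ \ge\
 \sum_a\one[E_{ija}]\,\one[b_a\ge c_0]-\sum_a\phi_{ija}(b_a)\,\one[E'_{ija}].
\end{equation}
Call $a$ a \emph{winner} if it contributes to the first sum. The term of a
winner has size at least $\Lambda_i$, and $\phi_{ija}(b_a)=1$. If there is no
winner, the right side is at most $0$. If there are two or more, each of them
also contributes $1$ to the second sum, and again the right side is at most
$0$. If $a$ is the only winner, the right side is at most
$1-\sum_{a'\ne a}\phi_{ija'}(b_{a'})$. When this is positive, the other terms
have total size less than $\Lambda_i/2$, so the left side is $1$. This proves
\eqref{eq:point}.

We now sum over the checks and regroup by frame. Define
\[
 X_a=\sum_{(i,j)}\one[E_{ija}],\qquad
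 Y_a=\sum_{(i,j)}\phi_{ija}(B_a)\,\one[E'_{ija}],
\]
where $(i,j)$ runs over the checks with $i\in\cF$ that read $a$. Each summand
lies in $[0,1]$ and is a function of the family $(U_{ija'})_{a'}$ of its own
check. By (I2), the summands in each sum are pairwise independent. Hence
$\operatorname{Var}X_a\le\E X_a$ and $\operatorname{Var}Y_a\le\E Y_a$.

\emph{The first sum.} For $a\in\cA$ we have
\[
 \E\big[X_a\one[b_a\ge c_0]\big]\ge c_0\E X_a-\sqrt{\E X_a}
 \ge\frac{c_0}{2}\E X_a-\frac1{2c_0}.
\]
Also $\Prob[E_{ija}]\ge p_{ia}-1/Q$, a check reads at most $r$ frames, and
$r/Q\le p_i/2$. So $\sum_a\E X_a\ge\frac q2\sum_ip_i$. By \eqref{eq:hyp}, at
most $K|\cF|$ frames of $\cA$ occur in our sums. The first sum in
\eqref{eq:point}, added over all checks, therefore has expectation at least
\begin{equation}\label{eq:gain}
  \frac{c_0q}{4}\sum_{i\in\cF}p_i-\frac{K|\cF|}{2c_0}.
\end{equation}

\emph{The second sum.} Since $\phi_{ija}(b)\le(1+b/B_a)\phi_{ija}(B_a)$, frame
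$a$ contributes at most $(1+b_a/B_a)Y_a$ over all checks. By Cauchy--Schwarz,
\[
 \E\big[(1+b_a/B_a)Y_a\big]
 \le\E Y_a+B_a^{-1}\big(\E Y_a+\sqrt{\E Y_a}\big)\le3\E Y_a+B_a^{-2}.
\]
For every $w\ge0$,
\[
 \E\min\{1,w^2/U_{ija}^2\}\le\int_0^1\min\{1,w^2/\xi^2\}\,d\xi\le2w .
\]
By (I1), a union bound and $\Prob[E_{ija'}]\le p_{ia'}$, it follows that
\[
 \E\big[\phi_{ija}(B_a)\one[E'_{ija}]\big]\le2p_{ia}\sqrt{2B_a/c_0}\;p_i .
\]
With \eqref{eq:p} this gives $\sum_a\E Y_a\le3\sigma c_0^{-1/2}q\sum_ip_i$. By
the choice of $\sigma$, the second sum in \eqref{eq:point}, added over all
checks, has expectation at most
\begin{equation}\label{eq:cost}
  \frac{c_0q}{8}\sum_{i\in\cF}p_i+K|\cF| .
\end{equation}

Subtract \eqref{eq:cost} from \eqref{eq:gain}. The expected number of checks
with $|v_{ij}|\ge\Lambda_i/2$ is at least
\[
  \Big(\frac{c_0q\sigma}{8K}-\frac{2K}{c_0}\Big)|\cF|\ge|\cF| .
\]
So at some seed there are at least $|\cF|$ such checks. They belong to at
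least $|\cF|/q$ frames.
\end{proof}

\subsection{Invertibility of $\cH\cP$ on the past}
Let $d_0$ be the least power of two with $d_0\ge8/\eps$, and put $\tau=d_0R$.

\begin{lemma}\label{lem:old}
Let $t\le T$, let $F\subseteq[t]$ be $\eps$-dense, and let $u=\cP x$. Suppose
that the steps of age at most $\tau$ contribute less than half of
$\norm[\dagger]{u}$. Then
$\norm[\star]{x}\le\ell^{O(1)}\norm[\dagger,F]{\cH u}$.
\end{lemma}

\begin{proof}
Scale $x$ so that $\norm[\star]{x}=(R/2)^{\mu/2}$. There are
$n=\lfloor t/R\rfloor$ complete frames. Give frame $a\le n$ the \emph{rank}
$n-a+1$. For each power of two $d\ge d_0$, let $\cA_d$ be the set of frames
with rank in $[d,2d)$. Their steps have age at least $dR/2$. Put
\[
 \Theta_d=\frac1d\sum_{a\in\cA_d}\theta_a,\qquad\gamma=\frac{1+\mu}{4}.
\]

\emph{Step 1: the choice of scale.} By \eqref{eq:contract} we have
$\norm[\star]{u}\le\norm[\star]{x}$. With Cauchy--Schwarz this gives, for
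every $d$,
\begin{equation}\label{eq:upper}
 \sum_{a\in\cA_d}\theta_a^4\le d^{-\mu},\qquad
 \sum_{a\in\cA_d}\theta_a^2\le d^{1-2\gamma}.
\end{equation}
At most $\ell$ of the sets $\cA_d$ are nonempty, and they cover all steps of
age above $\tau$. By the hypothesis and \eqref{eq:pre}, one of them
contributes at least $\norm[\star]{x}/(2\ell L_0(T))$ to $\norm[\dagger]{u}$.
Since $\norm[1]{u^{(a)}}\le\sqrt{2R}\,\theta_a^2$, this set satisfies
$\sum_{a\in\cA_d}\theta_a^2\ge d^{1-2\gamma}/M$. H\"older's inequality
$\sum\theta_a^2\le(\sum\theta_a)^{2/3}(\sum\theta_a^4)^{1/3}$ and
\eqref{eq:upper} then give $d^\gamma\Theta_d\ge M^{-3/2}$.

From now on let $d\ge d_0$ be a power of two that maximizes
$d^\gamma\Theta_d$. Then $d\le n$, and
\begin{equation}\label{eq:max}
 \Theta_d\ge\frac Z\Gamma\,d^{-\gamma},\qquad
 \Theta_{\rho d}\le\rho^{-\gamma}\Theta_d\quad\text{for }\rho=2,4,8,\dots
\end{equation}
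Let $\cR$ be the set of frames of rank less than $d$, and $\cA$ the set of
frames of rank less than $2d$. Call the frames of rank at least $2d$
\emph{old}.

\emph{Step 2: most frames of $\cR$ read the signal.} If $i\in\cR$ and
$a\in\cA_d$, then $1\le i-a<2d$. Hence
$(\beta_0*(\theta\one_{\cA_d}))(i)\ge\Theta_d/2$. By \eqref{eq:spec},
\eqref{eq:upper} and \eqref{eq:max}, replacing $\beta_0$ by $\beta$ changes
this quantity by more than $\Theta_d/4$ for at most
$16\lambda^2\Gamma^2d\le\eps d/16$ frames. All other $i\in\cR$ satisfy
\begin{equation}\label{eq:signal}
  \sum_{a\in\cA}\beta(i-a)\theta_a\ge\Theta_d/4 .
\end{equation}

\emph{Step 3: the old frames.} For old $a$ put
$w_a=\sum_{i\in\cR}\beta(i-a)$ and $\omega_a=w_a\theta_a/\Theta_d$. We claim
that
\begin{equation}\label{eq:load}
  \sum_{a\text{ old}}\big(\omega_a+\omega_a^{4/5}\big)\le K_1d .
\end{equation}
Consider one set $\cA_{\rho d}$, with $\rho\ge2$. Until the claim is proved,
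sums run over this set.

Suppose first that $\rho\le\Gamma^{10/\mu}$, so that
$\lambda\Gamma\sqrt\rho\le1$. Every $i\in\cR$ has $i-a\ge\rho d/2$. By
\eqref{eq:spec}, \eqref{eq:upper} and \eqref{eq:max},
\[
 \sum\omega_a
 \le\frac{2d\,\Theta_{\rho d}+\lambda\sqrt d\,(\rho d)^{1/2-\gamma}}{\Theta_d}
 \le\big(2+\lambda\Gamma\sqrt\rho\big)\,d\rho^{-\gamma}\le3d\rho^{-\gamma}.
\]
By concavity,
\[
 \sum\omega_a^{4/5}\le(\rho d)^{1/5}\big(3d\rho^{-\gamma}\big)^{4/5}
 \le3d\rho^{-\mu/5}.
\]

Suppose next that $\rho>\Gamma^{10/\mu}$. We have $w_a\le Z$ and
$\sum w_a\le Zd$. H\"older's inequality, \eqref{eq:upper} and \eqref{eq:max}
give
\begin{align*}
 \sum\omega_a&\le\Theta_d^{-1}\Big(\sum w_a^{4/3}\Big)^{3/4}
     \Big(\sum\theta_a^4\Big)^{1/4}\le\Gamma d\rho^{-\mu/4},\\
 \sum\omega_a^{4/5}&\le\Theta_d^{-4/5}\Big(\sum w_a\Big)^{4/5}
     \Big(\sum\theta_a^4\Big)^{1/5}\le\Gamma^{4/5}d\rho^{-\mu/5}.
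\end{align*}
In both cases $\cA_{\rho d}$ contributes at most $6d\rho^{-\mu/10}$ to
\eqref{eq:load}. The sum over $\rho=2,4,\dots$ is
$6d/(2^{\mu/10}-1)\le K_1d$, as claimed.

Set $B_a=1$ on $\cA$, and $B_a=\max\{1,\omega_a^{-2/5}\}$ for old $a$ with
$\omega_a>0$. Old frames with $\omega_a=0$ contribute nothing to the checks of
$\cR$, and we omit them. We have $B_a^{-2}\le\omega_a^{4/5}$ and
$\omega_a\sqrt{B_a}=\max\{\omega_a,\omega_a^{4/5}\}$ for old $a$. So
\eqref{eq:load} gives
\begin{equation}\label{eq:B}
 \sum_aB_a^{-2}\le(2+K_1)d,\qquad
 \sum_{i\in\cR}\ \sum_{a\text{ old}}\beta(i-a)\theta_a\sqrt{B_a}
 \le K_1d\,\Theta_d .
\end{equation}
By Markov's inequality, all but $\eps d/16$ of the frames $i\in\cR$ satisfy
\begin{equation}\label{eq:quiet}
 \sum_{a\text{ old}}\beta(i-a)\theta_a\sqrt{B_a}\le16K_1\Theta_d/\eps .
\end{equation}

\emph{Step 4: conclusion.} Call a frame \emph{received} if at least $\eps R/2$
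of its steps lie in $F$. The $d-1$ frames of $\cR$, together with fewer than
$R$ later steps, form a suffix of $[t]$. Since $F$ is $\eps$-dense, at least
$\eps(d-1)/2-1\ge\eps d/4$ frames of $\cR$ are received. Let $\cF$ consist of
those that also satisfy \eqref{eq:signal} and \eqref{eq:quiet}. Then
$|\cF|\ge\eps d/8$.

The first condition of \eqref{eq:hyp} follows from \eqref{eq:B}, because
$8(2+K_1)/\eps\le K$. The second follows from \eqref{eq:signal} and
\eqref{eq:quiet}, because $1+64K_1/\eps\le K$. By Lemma~\ref{lem:dominant},
at least $\eps d/(8q)$ received frames $i\in\cR$ satisfy
\[
 \norm[\infty]{v_i}\ge\frac{\Theta_d^2}{16}
 \ge\frac{d^{-(1+\mu)/2}}{16\Gamma^2}.
\]
Their steps have age at most $dR$. By \eqref{eq:out},
\[
 \norm[\dagger,F]{\cH u}
 \ge\frac{\eps d}{8q}\cdot(dR)^{-(1-\mu)/2}\cdot
     \frac{c_0'\,d^{-(1+\mu)/2}}{16\Gamma^2}
 \ge\frac{\eps c_0'}{128\,q\,\Gamma^2\sqrt R}\,\norm[\star]{x}.\qedhere
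\]
\end{proof}

\section{The encoding matrix}\label{sec:matrix}

It remains to protect the last $\tau$ steps and to remove the horizon. For
$L\ge1$, call a causal matrix $\C$ of horizon $T$ an \emph{$(\eps,L)$-code} if
$\norm{\C}\le1$ and $\norm[\star]{x}\le L\norm[\dagger,F]{\C x}$ for all
$t\le T$, all $\eps$-dense $F\subseteq[t]$ and all $x$.

\begin{lemma}[\textbf{Extending the horizon}]\label{lem:extend}
There are integer constants $C_1$ and $k_2$ such that the following holds for
all large $T$, with $\ell=\lceil\log T\rceil$. Given an $(\eps,L)$-code
$\mathcal S$ of horizon $\ell^{C_1}$ with $k'$ outputs per step, one can
compute in polynomial time an $(\eps,\ell^{C_1}L)$-code of horizon $T$ with
$4k'+k_2$ outputs per step. The new code is $\cP$ followed by a matrix with
$\ell^{O(1)}$ nonzero entries in each row.
\end{lemma}

\begin{proof}
Take $C_1$ so large that $2\tau\le\ell^{C_1}$. Let $u=\cP x$, and transmit
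$\cH u$. In addition, on each window $(b\tau,(b+2)\tau]$ with $b\ge0$, run two
fresh copies of $\mathcal S$, one on each coordinate of $u$. Each step lies in
at most two windows. So the resulting map $\C'$ has $4k'+O(1)$ outputs per
step and norm $\ell^{O(1)}$.

Fix $t$, $F$ and $x$. If the hypothesis of Lemma~\ref{lem:old} holds, then
$\norm[\star]{x}\le\ell^{O(1)}\norm[\dagger,F]{\C'x}$. Otherwise let $u'$ be
the part of $u$ of age at most $\tau$. By \eqref{eq:pre},
\[
 \norm[\star]{x}\le2L_0(T)\norm[1]{u'}\le2L_0(T)\sqrt{2\tau}\,\norm[2]{u'} .
\]
Some window contains all the steps of $u'$, and $F$ is $\eps$-dense within
that window at time $t$. The two copies of $\mathcal S$ on this window give
$\norm[2]{u'}\le L\norm[\dagger,F]{\C'x}$. Thus in both cases
$\norm[\star]{x}\le\ell^{O(1)}L\norm[\dagger,F]{\C'x}$. Divide $\C'$ by an
integer bound on its norm. None of the exponents above depends on $C_1$, so we
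may enlarge $C_1$ to cover them.
\end{proof}

The recursion starts from a code with a very large loss.

\begin{lemma}\label{lem:base}
For every $T$ one can write down an $(\eps,2^{2^{O(T^2)}})$-code of horizon
$T$, with $k=\lceil1/\eps\rceil$ outputs per step, in time $2^{O(T^2)}$.
\end{lemma}

\begin{proof}
Number the matrix positions that causality allows as $e=1,2,\dots$; there are
at most $kT^2$. Put $2^{2^e}$ in position $e$. If $F$ is $\eps$-dense, the last
$d$ steps contain at least $d$ surviving rows, for every $d\le t$. So the last
$t$ surviving rows form a $t\times t$ matrix whose diagonal positions are all
allowed. Its determinant is a nonempty signed sum of distinct powers of two,
and hence a nonzero integer. By Cramer's rule the entries of its inverse are
at most $2^{2^{O(T^2)}}$ in absolute value. The age weights, and the scaling
to norm at most $1$, preserve a bound of this form.
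\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat a finite horizon $T$. If $T$ is below a suitable constant, use
Lemma~\ref{lem:base}. Otherwise put $T_0=T$ and
$T_{j+1}=\lceil\log T_j\rceil^{C_1}$. Then $T_4$ is polynomial in
$\log\log\log\log T$, so $T_4^2=o(\log\log\log T)$. Lemma~\ref{lem:base} gives
an $(\eps,\log T)$-code of horizon $T_4$. Four applications of
Lemma~\ref{lem:extend} give an $(\eps,(\log T)^{O(1)})$-code of horizon $T$
with a constant number of outputs per step. It is computed in time polynomial
in $T$. By Lemmas~\ref{lem:sketch} and~\ref{lem:extend}, it and its transpose
can be applied with $T(\log T)^{O(1)}$ operations.

For $h\ge1$ let $\C^{(h)}$ be this code for horizon $2^h$, with $\eps/2$ in
place of $\eps$. The matrix $\C$ sends step $j$ of $\C^{(h)}x/(2h)$ at time
$\psi_h(j)$. Here $\psi_1(j)=j$, and for $h\ge2$
\[
 \psi_h(j)=\begin{cases}
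   2^{h-2}+\lceil j/2\rceil,&j\le2^{h-1},\\
   j,&2^{h-1}<j\le2^h .
 \end{cases}
\]
Since $\psi_h(j)\ge j$, the matrix $\C$ is causal. Each time carries at most
three steps of the codes $\C^{(h)}$. Also $\norm{\C}^2\le\sum_h(2h)^{-2}\le1$.
Only horizons up to $4t$ occur in $\C_t$, so $\C$ is explicit and item (3)
holds.

For item (2), let $h\ge1$ be least with $t\le2^h$, and let
$F'=\{j\le t:\psi_h(j)\in F\}$. The map $\psi_h$ sends each suffix $[j,t]$
onto the suffix $[\psi_h(j),t]$, which is at least half as long. Hence $F'$ is
$(\eps/2)$-dense. Moving a step later can only increase its weight in
$\norm[\dagger]{\cdot}$. Therefore
\[
 \norm[\star]{x}\le(2h)^{O(1)}\norm[\dagger,F']{\C^{(h)}x}
 \le(2h)^{O(1)}\norm[\dagger,F]{\C x}.\qedhere
\]
\end{proof}

\section{Comparing the analog and discrete settings: Rounding}
\label{sec:discrete}

A causal map on strings of length $T$ is a \emph{tree code of distance
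$\delta$} if, whenever two inputs first differ at step $a$, their encodings
differ on at least a $\delta$ fraction of $[a,b]$, for every $b\in[a,T]$.

\begin{corollary}
Let $\C$ be as in Theorem~\ref{thm:main}, let $T\ge2$, and put
$L=C(\log2T)^C$. Restrict the inputs to $\{0,\dots,T\}$ and round each output
to the nearest multiple of $\eta=1/(2kT\lceil L\rceil)$. The result is a tree
code of length $T$ and distance $1-\eps$. Its output alphabet has size
$T^{O(1)}$, so its rate is constant.
\end{corollary}

\begin{proof}
Each output has size at most $\norm[2]{x}\le T^{3/2}$, which bounds the
alphabet. Let $x$ and $x'$ first differ at $a$, and let $F$ be the set of
steps at which the rounded encodings agree. By causality $F$ contains all
steps before $a$. Suppose that $|F\cap[a,t]|\ge\eps(t-a+1)$ for some
$t\in[a,T]$, and take the least such $t$. By minimality, every suffix of
$[a,t]$ has at least an $\eps$ fraction of its steps in $F$. So $F\cap[t]$ is
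$\eps$-dense. Theorem~\ref{thm:main} now gives
\[
 1\le\norm[\star]{x-x'}\le L\,\norm[\dagger,{F\cap[t]}]{\C(x-x')}
 \le LkT\eta\le\tfrac12,
\]
a contradiction.
\end{proof}

\appendix
\section{Least absolute deviations by subgradient steps}

The following is a variant of the subgradient method of Polyak \cite{Pol69}.
It does not need to know the size of the noise.

\begin{lemma}\label{lem:polyak}
Let $J$ be a matrix with $\norm[2]{w}/L\le\norm[1]{Jw}\le\norm[2]{w}$ for all
$w$. Let $z=Jx+y$ and $f(w)=\norm[1]{Jw-z}$. Starting from any $w_0$, put
\[
  w_{j+1}=w_j-\tfrac12f(w_j)\,J^{\mathsf T}\operatorname{sign}(Jw_j-z).
\]
Let $\hat x$ be the point among $w_0,\dots,w_N$ with the least value of $f$.
Then
\[
 \norm[2]{\hat x-x}\le3L\norm[1]{y}+Le^{-N/(18L^2)}\norm[2]{w_0-x}.
\]
\end{lemma}

\begin{proof}
The vector $g_j=J^{\mathsf T}\operatorname{sign}(Jw_j-z)$ is a subgradient of
$f$ at $w_j$, and $\norm[2]{g_j}\le1$. Suppose that $f(w_j)\ge2\norm[1]{y}$.
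Then $\langle g_j,w_j-x\rangle\ge f(w_j)-f(x)\ge f(w_j)/2$, and
$f(w_j)\ge\frac23\norm[1]{J(w_j-x)}$. Hence
\[
 \norm[2]{w_{j+1}-x}^2\le\norm[2]{w_j-x}^2-\tfrac14f(w_j)^2
 \le\Big(1-\frac1{9L^2}\Big)\norm[2]{w_j-x}^2 .
\]
So either some iterate has $f(w_j)<2\norm[1]{y}$, or
$f(w_N)\le\norm[1]{y}+e^{-N/(18L^2)}\norm[2]{w_0-x}$. The lemma follows, since
$\norm[2]{\hat x-x}\le L\big(f(\hat x)+\norm[1]{y}\big)$.
\end{proof}

\begin{thebibliography}{ABN$^+$92}

\bibitem[ABN$^+$92]{ABNNR92} N.~Alon, J.~Bruck, J.~Naor, M.~Naor and R.~Roth.
Construction of asymptotically good low-rate error-correcting codes through
pseudo-random graphs. \emph{IEEE Trans. Inform. Theory} 38, 1992.

\bibitem[AEL95]{AEL95} N.~Alon, J.~Edmonds and M.~Luby. Linear time erasure
codes with nearly optimal recovery. \emph{FOCS}, 1995.

\bibitem[AKO11]{AKO11} A.~Andoni, R.~Krauthgamer and K.~Onak. Streaming
algorithms via precision sampling. \emph{FOCS}, 2011.

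\bibitem[BCY22]{BCY22} I.~Ben Yaacov, G.~Cohen and T.~Yankovitz. Explicit
binary tree codes with sub-logarithmic size alphabet. \emph{STOC}, 2022.

\bibitem[CHS18]{CHS18} G.~Cohen, B.~Haeupler and L.~J. Schulman. Explicit
binary tree codes with polylogarithmic size alphabet. \emph{STOC}, 2018.

\bibitem[CSS26]{CSS26} G.~Cohen, L.~J. Schulman and P.~Srivastava. The
rate-immediacy barrier in explicit tree code constructions. \emph{CCC}, 2026.
arXiv:2504.09388.

\bibitem[DO26]{DO26} S.~Dittmer and R.~Ostrovsky. Explicit $O(1)$ tree code.
arXiv:2611.35200, 2026.

\bibitem[FLM77]{FLM77} T.~Figiel, J.~Lindenstrauss and V.~D. Milman. The
dimension of almost spherical sections of convex bodies. \emph{Acta Math.}
139, 1977.

\bibitem[FM12]{FM12} M.~Fickus and D.~G. Mixon. Numerically erasure-robust
frames. \emph{Linear Algebra Appl.} 437, 2012.

\bibitem[GG81]{GG81} O.~Gabber and Z.~Galil. Explicit constructions of
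linear-sized superconcentrators. \emph{J. Comput. System Sci.} 22, 1981.

\bibitem[GLR10]{GLR10} V.~Guruswami, J.~R. Lee and A.~Razborov. Almost
Euclidean subspaces of $\ell_1^N$ via expander codes. \emph{Combinatorica} 30,
2010.

\bibitem[Ind02]{Ind02} P.~Indyk. Explicit constructions of selectors and
related combinatorial structures, with applications. \emph{SODA}, 2002.

\bibitem[Ind07]{Ind07} P.~Indyk. Uncertainty principles, extractors, and
explicit embeddings of $\ell_2$ into $\ell_1$. \emph{STOC}, 2007.

\bibitem[IS10]{IS10} P.~Indyk and S.~Szarek. Almost-Euclidean subspaces of
$\ell_1^N$ via tensor products: a simple approach to randomness reduction.
\emph{RANDOM}, 2010.

\bibitem[Kas77]{Kas77} B.~S. Kashin. Diameters of some finite-dimensional sets
and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41,
1977.

\bibitem[LN97]{LN97} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}, second
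edition. Cambridge University Press, 1997.

\bibitem[MVV87]{MVV87} K.~Mulmuley, U.~V. Vazirani and V.~V. Vazirani.
Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.

\bibitem[Pol69]{Pol69} B.~T. Polyak. Minimization of unsmooth functionals.
\emph{USSR Comput. Math. Math. Phys.} 9, 1969.

\bibitem[Rag88]{Rag88} P.~Raghavan. Probabilistic construction of
deterministic algorithms: approximating packing integer programs.
\emph{J. Comput. System Sci.} 37, 1988.

\bibitem[Sch81]{Sch81} G.~Schechtman. Random embeddings of Euclidean spaces in
sequence spaces. \emph{Israel J. Math.} 40, 1981.

\bibitem[Sch96]{Sch96} L.~J. Schulman. Coding for interactive communication.
\emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem[SM06]{SM06} A.~Sahai and S.~Mitter. The necessity and sufficiency of
anytime capacity for stabilization of a linear system over a noisy
communication link, Part I. \emph{IEEE Trans. Inform. Theory} 52, 2006.

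\bibitem[SS19]{SS19} L.~J. Schulman and P.~Srivastava. Online codes for analog
signals. \emph{IEEE Trans. Inform. Theory} 65, 2019. arXiv:1707.05199.

\bibitem[TUZ07]{TUZ07} A.~Ta-Shma, C.~Umans and D.~Zuckerman. Lossless
condensers, unbalanced expanders, and extractors. \emph{Combinatorica} 27,
2007.

\bibitem[Wan26]{Wan26} H.~Wang. Explicit asymptotically good linear tree codes
with efficient decoding. arXiv:2612.00857, 2026.

\bibitem[Yan25]{Yan25} T.~Yankovitz. CHS-alike $1/O(\log\log n)$-rate tree
codes from elementary binary shifts. Preprint, 2025.

\end{thebibliography}
\end{document}
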